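\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=black}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ind}{\mathrm{Ind}}
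\newcommand{\ord}{\mathrm{ord}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\KTF}{\mathrm{KTF}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\oB}{\overline B}
\newcommand{\oN}{\overline N}
\newcommand{\on}{\bar n}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\renewcommand{\Re}{\mathrm{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Hankel Transforms and Poisson Summation in Higher Rank]{Beyond Endoscopy: Hankel Transforms and Poisson Summation Formulae for Rankin--Selberg, Exterior Square and Exceptional $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the first part of this paper, we decompose the Hankel transform on Kuznetsov orbital integrals into one-dimensional Fourier transforms, one for each weight, and multiplications by additive characters. The formula holds over every local field of characteristic zero. It covers the Rankin--Selberg $L$-functions of $\GL_a\times\GL_b$, the exterior square, the standard $L$-functions in type $D_n$, the half-spin $L$-function in type $D_5$ and the degree $27$ $L$-function of $E_6$. In the second part, we use the decomposition to give a direct proof of the corresponding Poisson summation formulae over any number field, with all boundary terms.
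\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Tate's thesis \cite{Tat67}, and in its extension to $\GL_n$ by Godement and Jacquet \cite{GJ72}, the functional equation of an $L$-function is the Mellin transform of a Poisson summation formula. Braverman and Kazhdan \cite{BK00} and Ng\^o \cite{Ngo20} proposed that every representation $\rho$ of a dual group has its own Fourier transform and its own summation formula. The local theory has advanced considerably, see \cite{LN24,HY26}. However, a transform defined by its eigenvalues gives no reason for a summation formula to hold, and such formulae are often deduced from known functional equations, as in \cite{GGH26}.

Sakellaridis \cite{Sak19,Sak22} suggested descending the Fourier transform to the orbital integrals of the Kuznetsov formula, which are functions on a torus. The result is called the Hankel transform. For the standard representation of $\GL_n$, Jacquet \cite{Jac03} had shown that it is a composition of one-dimensional Fourier transforms and elementary corrections. Sakellaridis \cite{Sak22} found such a formula for the symmetric square of $\GL_2$; see \cite{DW26} for related global work. Z.~Li \cite{Li24} turned Jacquet's formula for $\GL_2$ into a direct proof of a Poisson summation formula with boundary terms. He singled out the decomposition of other Hankel transforms as the main obstacle to going further.

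In this paper we solve the decomposition problem, and prove the summation formula, for every $\rho$ that comes from a parabolic subgroup with abelian unipotent radical in a simply laced group $\widetilde G$. If $G$ denotes the Levi subgroup, the cases are the following.
\[
\begin{array}{c|ccccc}
\widetilde G& A_{a+b-1}&D_n&D_{n+1}&E_6&E_7\\ \hline
G_{\mathrm{der}}&\SL_a\times\SL_b&\SL_n&\Spin_{2n}&\Spin_{10}&E_6\\
\rho&\std\otimes\std&\wedge^2&\std&\text{half-spin}&27
\end{array}
\]
The weights of $\rho$ are cocharacters of a maximal torus $T$ of $G$. Sort them by their heights, which run through $m,m-1,\dots,-m$. For a weight $\lambda$ put
\begin{equation}\label{eq_Fl}
\BF_\lambda\varphi(t)=\int_{F^\times}\varphi(\lambda(x)t)\,\psi(x)|x|^{\frac12}\ud^\times x,
\end{equation}
and let $\CF_\mu$ be the product of the $\BF_\lambda$ over the weights of height $\mu$. Let $I_c$ be the set of simple roots that join a weight of height $c+\frac12$ to one of height $c-\frac12$, and let $\psi_c$ be multiplication by $\psi(-\sum_{\alpha\in I_c}\alpha(t))$. We prove that the Hankel transform is
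\begin{equation}\label{eq_main}
\CH_\rho=\CF_{-m}\circ\psi_{-m+\frac12}\circ\CF_{-m+1}\circ\cdots\circ\CF_{m-1}\circ\psi_{m-\frac12}\circ\CF_m .
\end{equation}
More precisely, \eqref{eq_main} is the descent (Theorem \ref{thm_hankel}) of an explicit unitary operator on the Whittaker space. This operator commutes with $G$ (Theorem \ref{thm_equiv}) and acts on every irreducible generic representation by its $\gamma$-factor (Theorem \ref{thm_gamma}).

For example, in the Rankin--Selberg case $G\cong\{(g,g')\in\GL_a\times\GL_b:\det g=\det g'\}$, and the weights are $\epsilon_i+\epsilon'_j$. For $d=2,\dots,a+b$ in turn, one applies the Fourier transforms with $i+j=d$ and then multiplies by
\[
\psi\Big(-\sum_{\substack{1\le i<a\\ 1\le d-i\le b}}\frac{t_i}{t_{i+1}}-\sum_{\substack{1\le j<b\\ 1\le d-j\le a}}\frac{t'_j}{t'_{j+1}}\Big).
\]
The case $b=1$ is Jacquet's formula.

Over a number field $k$, we prove in Theorem \ref{thm_psf} that the diagram
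\[
\xymatrix{\CD_\rho(\BA)\ar[rr]^{\CH_{\rho,\BA}}\ar[rd]_{\KTF_\rho}&&\CD_{\rho^\vee}(\BA)\ar[ld]^{\KTF_{\rho^\vee}}\\&\BC&}
\]
commutes. Here $\CD_\rho(\BA)$ is a space of orbital integrals whose basic vectors represent $L(\frac12,\cdot,\rho)$. The functional $\KTF_\rho$ is the sum over $T(k)$ plus one explicit boundary sum for each height. There are no auxiliary local conditions on the test function, and the proof uses no automorphic forms. For $\GL_2$ the boundary sums are those of \cite{Li24}.

The method is to realize the Whittaker space on the opposite Borel subgroup $\oB$. There the mysterious factors $\psi_c$ become left translations by unipotent elements, and equivariance can be checked one simple root at a time. The same computation shows that each partial product of \eqref{eq_main} takes values in functions on a spherical variety. The regular functions on these varieties give the estimates needed globally.

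Several earlier ideas enter. Sakellaridis and Venkatesh \cite[\S9.5]{SV17} interpreted Rankin--Selberg unfolding as a sequence of fiberwise Fourier transforms. Our chain of varieties is a uniform version of the unfoldings in \cite{JPSS83,JS90,Gin95a,Gin95b}; see also \cite{MWZ24}. The order of the factors was suggested by the geometric crystal on matrices \cite{BK00} and the geometric RSK correspondence \cite{OSZ14}. The Baxter operators of the Toda chain \cite{GLO08} are real analogues of Hankel transforms, and the bi-fundamental Baxter operator of Schrader and Shapiro \cite{SS19} is a $q$-difference analogue of the Rankin--Selberg case.

Let us also state the limits of the result. The functional equations of these $L$-functions were already known \cite{Sha90}. We use them only in the last section, to identify the multiplier on $p$-adic representations outside the principal series. The decomposition problem for a general $\rho$ is not settled here.

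\subsection{Organization of the Paper}
Section \ref{sec_local} constructs the Fourier transform on the Whittaker space, the spaces of test functions and the Hankel transform. Section \ref{sec_global} proves the Poisson summation formula. In Section \ref{sec_feq} we compute the multiplier on principal series, identify the basic vector and derive the global functional equation. In Section \ref{sec_iso} we isolate a single local component and obtain the multiplier in general.

\subsection{Notations and Conventions}
\begin{itemize}
\item $\widetilde G$ is a split, simple, simply connected, simply laced group of rank at least $2$, pinned over $\BZ$. Its simple roots are $\Delta\cup\{\alpha_0\}$, where $\alpha_0$ has coefficient $1$ in the highest root. The Levi subgroup with simple roots $\Delta$ is $G$, with opposite Borel subgroups $B=TN$ and $\oB=T\oN$.
\item We identify roots with coroots, so that the root lattice is $X_*(T)$, and we write $(\ ,\ )$ for the pairing. The fundamental weight of $\alpha_0$ is a character of $G$, denoted by $\det$. The weights of $\rho$ form the set $\Psi$ of roots $\lambda$ with $(\det,\lambda)=1$. Half the sum of the positive roots of $G$ is $\eta$, and $\ell_\mu=\eta-\mu\det$.
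\item For $\alpha\in\Delta$ we have $x_\alpha(z)=\exp(ze_\alpha)$ and $y_\alpha(z)=\exp(zf_\alpha)$, with $[e_\alpha,f_\alpha]=\alpha$. The parabolic subgroup generated by $\oB$ and $x_\alpha$ is $P_\alpha$.
\item $F$ is a local field of characteristic zero and $\psi$ is a nontrivial additive character. It is extended to $N$ and $\oN$ by $\psi(x_\alpha(z))=\psi(y_\alpha(z))=\psi(z)$. Additive measures are self-dual and $\ud^\times x=\ud x/|x|$. We often write $X$ for $X(F)$. The standard maximal compact subgroup of $G(F)$ is $K$.
\item The \emph{unramified case} means that $F$ is non-Archimedean, with ring of integers $\Fo$ and residue field of order $q$, that $\psi$ has conductor $\Fo$, and that the residue characteristic is large in terms of $G$.
\item Induction is unitary, so that induced spaces consist of half-densities. On $\oB$ we use the left Haar measure $\ud t\ud\on$. With $\delta$ the modulus character of $B$, we identify $L^2(N,\psi\backslash G)$ with $L^2(\oB)$ by sending $f$ to $\varphi(t\on)=\delta^{-\frac12}(t)f(t\on)$. The action of $G$ on this space is $R$.
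\item $\CS$ denotes Schwartz spaces, in the sense of \cite{AG08} if $F$ is Archimedean. Schwartz sections extend by zero from Zariski open subsets, and they decompose along finite Zariski open covers.
\end{itemize}

\section{Local Theory}\label{sec_local}

\subsection{Levels and Cuts}

The \emph{height} of $\lambda\in\Psi$ is $(\eta,\lambda)$. Every weight other than the lowest can be lowered by a simple root, and every weight other than the highest can be raised. The longest Weyl element of $G$ permutes $\Psi$ and negates $\eta$. Hence the heights are $m,m-1,\dots,-m$ for some positive $m\in\frac12\BZ$.

\begin{dfn}
The \emph{level} $\Lambda_\mu$ is the set of weights of height $\mu$. A \emph{cut} is one of the numbers $c=m+\frac12,m-\frac12,\dots,-m-\frac12$. An \emph{edge} of $c$ with \emph{label} $\alpha\in\Delta$ is a pair $\lambda\in\Lambda_{c+\frac12}$, $\lambda-\alpha\in\Lambda_{c-\frac12}$. The set of labels is $I_c$.
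\end{dfn}

\begin{lem}\label{lem_comb}\hfill
\begin{enumerate}
\item The weights in a level are mutually orthogonal. The edges of a cut have distinct labels.
\item $\Sigma_c=\Lambda_{c+\frac12}\cup(-\Lambda_{c-\frac12})\cup(\Delta\smallsetminus I_c)$ is a base of the root system of $\widetilde G$. Its closed chamber $\CC_c$ contains $\ell_{c\pm\frac12}$.
\item The edges of $c$ form a path through all the weights of the adjacent levels.
\end{enumerate}
\end{lem}

\begin{proof}
The sum of two weights is not a root. So for distinct $\lambda,\lambda'\in\Psi$ we have $(\lambda,\lambda')\in\{0,1\}$, and the value is $1$ exactly when $\lambda-\lambda'$ is a root of $G$. In that case the heights differ. If $\lambda\ne\lambda'$ are upper ends of edges labelled $\alpha$, then $(\lambda,\lambda')=(\lambda,\lambda'-\alpha)+1\ge1$. This proves (1).

The function $\ell_c$ takes half-integral values on $\pm\Psi$ and is the usual height on the roots of $G$, so it defines a positive system. The roots of value $\frac12$ are $\Lambda_{c+\frac12}\cup(-\Lambda_{c-\frac12})$, and they are simple. The roots of value $1$ are $\Delta$, and the decomposable ones among them are $I_c$. A root of larger value is the sum of a positive root and an element of $\Delta$. This proves (2).

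Since $|\Sigma_c|=|\Delta|+1$, the graph formed by the edges has one more vertex than it has edges. It is a subgraph of the Dynkin diagram of $\Sigma_c$, which is a tree, so it is connected. Suppose that three edges with labels $\alpha,\beta,\gamma$ meet at $\lambda$. Their other ends are orthogonal, hence so are $\alpha,\beta,\gamma$. Then the weight $s_\alpha s_\beta s_\gamma\lambda$ pairs to $-1$ with $\lambda$, which is impossible.
\end{proof}

Let $\gamma_0,\dots,\gamma_l\in\Sigma_c$ be the consecutive vertices of the path. They lie alternately in $\Lambda_{c+\frac12}$ and $-\Lambda_{c-\frac12}$ and form a diagram of type $A$. The labels are $\alpha_i=\gamma_{i-1}+\gamma_i$. For $i\neq j$, the product $(\alpha_i,\alpha_j)$ is $-1$ if $|i-j|=2$ and $0$ otherwise. Define
\[
u_c=\prod_{i=1}^l y_{\alpha_i}(-1)\in\oN(\BZ),
\]
where, from left to right, the indices with $\gamma_i\in\Lambda_{c+\frac12}$ increase and the remaining indices decrease. Factors from the two classes commute with each other. The rule is unchanged when the path is reversed.

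\subsection{The Fourier Transform on the Whittaker Space}

Fix a level $\Lambda=\Lambda_\mu$. It is part of a base, so $a(x)=\prod_{\lambda\in\Lambda}\lambda(x_\lambda)$ identifies $\BG_m^\Lambda$ with a direct factor $A$ of $T$. Write $T=A\times T'$ and $Y=T'\oN$. Formula \eqref{eq_Fl} makes sense for functions on $\oB$. If $\varphi^-=\CF_\mu\varphi^+$, put
\begin{equation}\label{eq_Phi}
\Phi^+(x,y)=|x|^{-\frac12}\varphi^+(a(x)y),\qquad \Phi^-(\xi,y)=|\xi|^{-\frac12}\varphi^-(a(\xi)^{-1}y),
\end{equation}
where $|x|=\prod|x_\lambda|$. A change of variables gives
\begin{equation}\label{eq_FT}
\Phi^-(\xi,y)=\int_{F^\Lambda}\Phi^+(x,y)\psi(x\cdot\xi)\ud x.
\end{equation}
Thus $\CF_\mu$ is a unitary operator on $L^2(\oB)$. So is $M_c\varphi(b)=\varphi(u_cb)$.

\begin{dfn}
The Fourier transform on $L^2(N,\psi\backslash G)=L^2(\oB)$ is
\[
\CF_\rho=\CF_{-m}\circ M_{-m+\frac12}\circ\cdots\circ\CF_{m-1}\circ M_{m-\frac12}\circ\CF_m.
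\]
A \emph{stage} $\sigma$ is a position in this product. The stage $\mu^+$ comes just before $\CF_\mu$ is applied, and $\mu^-$ just after. We attach $\mu^\pm$ to the cut $\mu\pm\frac12$. Let $U_\sigma$ be the product of the operators applied before $\sigma$, and put $R_\sigma(g)=U_\sigma R(g)U_\sigma^{-1}$.
\end{dfn}

\begin{thm}\label{thm_equiv}
The unitary operator $\CF_\rho$ commutes with $G(F)$.
\end{thm}

For the proof we describe $R_\sigma$ on each $P_\alpha$. Fix $\Lambda=\Lambda_\mu$ and $\alpha\in\Delta$. By Lemma \ref{lem_comb}, there is at most one $\lambda^\dn\in\Lambda$ with $(\alpha,\lambda^\dn)=1$, and at most one $\lambda^\up\in\Lambda$ with $(\alpha,\lambda^\up)=-1$. They exist when $\alpha$ lies in $I_{\mu-\frac12}$ and in $I_{\mu+\frac12}$, respectively.

If both exist, then $(\lambda^\up,\lambda^\dn-\alpha)=1$. So $\beta=\lambda^\up-\lambda^\dn+\alpha$ is a simple root. It is orthogonal to $\alpha$, and $\beta|_A=\alpha^{-1}|_A$. It labels a second edge of the lower cut at $\lambda^\dn-\alpha$, and a second edge of the upper cut at $\lambda^\up+\alpha$. Conversely, if the $\alpha$-edge of either cut meets another edge of that cut at its end outside $\Lambda$, then both $\lambda^\dn$ and $\lambda^\up$ exist. Put $e'_\alpha=e_\alpha+f_\beta$ in this case and $e'_\alpha=e_\alpha$ otherwise. Then
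\[
H_\alpha=A\ltimes\exp(\BG_ae'_\alpha)\subset P_\alpha,\qquad H_\alpha\cap\oB=A.
\]

Let $S_{\alpha,\mu^+}$ be the connected subgroup of $H_\alpha$ with Lie algebra spanned by $\lambda^\up+e'_\alpha$, and let $S_{\alpha,\mu^-}$ be the one with Lie algebra spanned by $\lambda^\dn+e'_\alpha$. They are conjugate in $H_\alpha$ to $\lambda^\up(\BG_m)$ and $\lambda^\dn(\BG_m)$. We equip them with the homomorphism $\theta=0$ to $\BG_a$. If the weight in question does not exist, we take instead the group $x_\alpha(\BG_a)$, with $\theta(x_\alpha(z))=z$. In all cases $\oB$ embeds as a dense open subset of $S_{\alpha,\sigma}\backslash P_\alpha$.

\begin{lem}\label{lem_rank1}
The restriction of $R_\sigma$ to $P_\alpha$ is $\Ind_{S_{\alpha,\sigma}}^{P_\alpha}(\psi\circ\theta)$, realized on $L^2(\oB)$ by restriction.
\end{lem}

\begin{proof}
This is clear at the first stage $m^+$. We show that it is preserved by each factor of $\CF_\rho$.

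\emph{The factor $\CF_\mu$.} Identify $L^2(A)$ with $L^2(F^\Lambda)$ in the two ways given by \eqref{eq_Phi}. Let $A$ act by translations, and let $\exp(ze'_\alpha)$ act by the following multipliers or substitutions.
\begin{equation}\label{eq_table}
\begin{array}{l|l|l}
\text{existing weights}&\text{on }\Phi^+&\text{on }\Phi^-\\ \hline
\text{neither}&\psi(z)&\psi(z)\\
\lambda^\dn\text{ only}&\psi(zx_\dn)&\xi_\dn\mapsto\xi_\dn+z\\
\lambda^\up\text{ only}&x_\up\mapsto x_\up-z&\psi(z\xi_\up)\\
\text{both}&x_\up\mapsto x_\up-zx_\dn&\xi_\dn\mapsto\xi_\dn+z\xi_\up
\end{array}
\end{equation}
Each column defines a unitary representation of $H_\alpha$, and the Fourier transform \eqref{eq_FT} intertwines the two. A multiplier in the table equals $\psi(z\alpha(a))$ as a function of $a\in A$, so it describes the representation induced from $(x_\alpha(F),\psi)$. For a substitution, the point $(1,\dots,1)$ has an open orbit, and its stabilizer is $S_{\alpha,\mu^\pm}$. Hence the two representations are $\Ind_{S_{\alpha,\mu^\pm}}^{H_\alpha}(\psi\circ\theta)$. Induce the intertwiner from $H_\alpha$ to $P_\alpha$. Since $A\backslash\oB$ is dense in $H_\alpha\backslash P_\alpha$, the result is $\CF_\mu$.

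\emph{The factor $M_c$.} Left translation by $u_c$ replaces the inducing group $S$ by $u_c^{-1}Su_c$. If $\alpha\notin I_c$, then $u_c$ commutes with $x_\alpha$ and there is nothing to prove. Otherwise let $\alpha=\alpha_i$, with the path oriented so that $\lambda=\gamma_i$ is the upper end of the edge. Write $e_j,f_j,y_j$ for the objects attached to $\alpha_j$, with $f_0=f_{l+1}=0$. We have to show that
\begin{equation}\label{eq_key}
\Ad(u_c^{-1})(\lambda+e_i+f_{i-1})=(\lambda-\alpha_i)+e_i+f_{i+1}.
\end{equation}
The operator $\Ad(u_c^{-1})$ applies the $\Ad(y_j(1))$ with $j\not\equiv i\pmod 2$ in decreasing order, and those with $j\equiv i$ in increasing order.

The first family fixes $e_i$. Its members with $j>i+1$ fix $\lambda+f_{i-1}$. Since $(\alpha_{i\pm1},\lambda)=\pm1$, the next two act by
\[
\lambda+f_{i-1}\ \longmapsto\ \lambda+f_{i+1}+f_{i-1}+[f_{i+1},f_{i-1}]\ \longmapsto\ \lambda+f_{i+1}.
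\]
The members with $j<i-1$ fix the result.

The second family fixes $f_{i+1}$. Its members with $j<i$ fix $\lambda+e_i$. Next,
\[
\Ad(y_i(1))(\lambda+e_i)=(\lambda+f_i)+(e_i-\alpha_i-f_i)=(\lambda-\alpha_i)+e_i.
\]
The members with $j>i$ fix this, because $\lambda-\alpha_i=-\gamma_{i-1}$ is orthogonal to $\alpha_j$. This proves \eqref{eq_key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_equiv}]
At the last stage, as at the first, every $S_{\alpha,\sigma}$ is $x_\alpha(\BG_a)$. So $\CF_\rho$ commutes with all the $P_\alpha(F)$, and these generate $G(F)$.
\end{proof}

\subsection{Intermediate Varieties}

Fix a stage $\sigma$, attached to a cut $c$. Let $S\subset G$ be the connected $\BQ$-group generated by the groups $S_\alpha=S_{\alpha,\sigma}$, and put $X=X_\sigma=S\backslash G$.

\begin{prp}\label{prp_X}
The multiplication map $S\times\oB\to G$ is an open immersion. The maps $\theta$ extend to a homomorphism $\theta:S\to\BG_a$, and $R_\sigma=\Ind_S^G(\psi\circ\theta)$.
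\end{prp}

\begin{proof}
Let $\widetilde S\subset G\times\BG_a$ be generated by the graphs of the maps $\theta$. To study it we take $F=\BC$. For $s\in S_\alpha$, Lemma \ref{lem_rank1} shows that near $1\in\oB$ the operator $R_\sigma(s)$ is a local diffeomorphism fixing $1$, followed by a continuous multiplier whose phase at $1$ is $\psi(\theta(s))$. By composition, the same holds for every $(s,z)\in\widetilde S$, with phase $\psi(z)$. If $s\in\oB$, then $R_\sigma(s)$ is also a positive multiple of right translation by $s$. Hence $s=1$ and $\psi(z)=1$. So $\widetilde S\cap(\oB\times\BG_a)$ is a proper algebraic subgroup of $\BG_a$, and it is trivial. Thus $\widetilde S$ is a graph and $S\cap\oB=1$.

As $S_\alpha\oB$ is dense in $P_\alpha$, the closure of $S\oB$ is stable on the right under every $P_\alpha$. It is therefore $G$. Finally, for any $F$, the representations $R_\sigma$ and $\Ind_S^G(\psi\circ\theta)$ on $L^2(\oB)$ agree on each $P_\alpha$.
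\end{proof}

We regard $\oB$ as an open subset of $X$. Every $G(F)$-orbit in $X(F)$ is open and so meets $\oB(F)$; hence there is only one. The space of $R_\sigma$ consists of half-densities on $X(F)$, twisted through $\psi$ by the $\BG_a$-torsor $\widetilde X=\widetilde S\backslash(G\times\BG_a)$. Its Schwartz space $\CS(X)$ is spanned by the $G(F)$-translates of $\CS(\oB)$. Left translation by $u_c$ identifies the varieties of the two stages attached to $c$, and it preserves the coordinate $t$.

\begin{lem}\label{lem_reg}
For $\chi\in\CC_c\cap X^*(T)$, the function $p_\chi(t\on)=\chi(t)^{-1}$ is regular on $X$.
\end{lem}

\begin{proof}
Pull $p_\chi$ back to $G$. A component of its polar divisor is moved by some $P_\alpha$, and therefore meets the open set $SP_\alpha$. So it suffices to prove regularity on each $P_\alpha$.

Take the irreducible representation of $P_\alpha$ with a $\oB$-eigenvector of weight $-\chi$. Its weights are $-\chi+j\alpha$ with $0\le j\le(\chi,\alpha)$. It has a nonzero $S_\alpha$-invariant functional. This is clear if $S_\alpha$ is unipotent. Otherwise $S_\alpha$ is conjugate to $\lambda(\BG_m)$ or $\lambda'(\BG_m)$, where $(\lambda,\lambda')$ is the edge labelled $\alpha$. These tori fix the weight vectors with $j=(\chi,\lambda)$ and $j=-(\chi,\lambda')$, respectively, and both values are in range because $\chi\in\CC_c$. The resulting matrix coefficient is a nonzero multiple of $p_\chi$.
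\end{proof}

Let $E^+_\mu$ and $E_\mu^-$ be the varieties $\BG_a^\Lambda\times Y$, which contain $\oB$ through the coordinates $(x,y)$ and $(\xi,y)$ of \eqref{eq_Phi}. We record two facts about a level $\Lambda=\Lambda_\mu$.
\begin{enumerate}
\item[(a)] The weights of $\Lambda$ can be arranged in a row so that every pair of neighbours, in either order, is $(\lambda^\up,\lambda^\dn)$ for some $\alpha$. This follows from Lemma \ref{lem_comb}(3).
\item[(b)] If $\mu<0$, there is an $\alpha$ for which only $\lambda^\up$ exists. Indeed, $\sum_{\lambda\in\Lambda}\lambda$ pairs negatively with $\eta$, hence with some simple root. Likewise, if $\mu>0$ there is an $\alpha$ for which only $\lambda^\dn$ exists.
\end{enumerate}

\begin{lem}\label{lem_inner}
If $\mu<0$, then $\CF_\mu^{-1}\CS(X_{\mu^-})\subset\CS(X_{\mu^+})$. If $\mu>0$, then $\CF_\mu\CS(X_{\mu^+})\subset\CS(X_{\mu^-})$. If $\mu=0$, every regular function on $X_{0^\pm}$ is regular on $E_0^\pm$.
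\end{lem}

\begin{proof}
We treat $\mu\le0$ and $X=X_{\mu^+}$; the other case is symmetric. Each $\lambda\in\Lambda$ is $\lambda^\up$ for some $\alpha$. By \eqref{eq_table}, the part of $E^+_\mu$ where only $x_\lambda$ may vanish is the open subset $S_\alpha\backslash H_\alpha\oB$ of $X$. Since $\theta$ vanishes on $S_\alpha$, the section $\oB\to\widetilde X$ extends to this part. So $\oB\to\widetilde X$ extends to $E^+_\mu$ outside codimension two, and is \'etale over $X$ there. This proves the assertion for $\mu=0$.

Let $\mu<0$. The rational map $\BG_a^\Lambda\to\widetilde X$ given by $x\mapsto a(x)$ is equivariant for the substitutions in the middle column of \eqref{eq_table}. By (a) and (b), they generate a group containing $\SL(\Lambda)$ and a nontrivial translation, which is transitive. So the map is everywhere regular, and we get a morphism $E_\mu^+\to\widetilde X$. Its composition with $\widetilde X\to X$ is birational, and its Jacobian vanishes on no divisor. It is therefore an open immersion. Thus $\CF_\mu^{-1}\CS(\oB)\subset\CS(E^+_\mu)\subset\CS(X)$. Now take $G(F)$-translates.
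\end{proof}

\subsection{Spaces of Test Functions}

Let $\varphi$ be a smooth vector of $R_\sigma$ and let $p$ be a regular function on $X_\sigma$. If $F$ is non-Archimedean, we say that $\varphi$ \emph{decays along} $p$ when $p$ is bounded on the support of $\varphi$. If $F$ is Archimedean, we require instead that $p^jR_\sigma(D)\varphi\in L^2$ for all $j\ge0$ and all $D$ in the enveloping algebra of the real group $G(F)$. A stage is called \emph{central} if its cut satisfies $|c|\le\frac12$.

\begin{dfn}
The space $\CS_\rho$ consists of the smooth vectors $f\in L^2(N,\psi\backslash G)$ such that, at every central stage $\sigma$, the vector $U_\sigma f$ decays along all regular functions.
\end{dfn}

This space is stable under $G(F)$ and its Lie algebra.

\begin{prp}\label{prp_contains}
For every stage $\sigma$, the space $U_\sigma^{-1}\CS(X_\sigma)$ is contained in $\CS_\rho$, and it contains either $\CS(N,\psi\backslash G)$ or $\CF_\rho^{-1}\CS(N,\psi\backslash G)$.
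\end{prp}

\begin{proof}
By Lemma \ref{lem_inner}, these spaces increase as $\sigma$ moves from either end toward a central stage. Schwartz sections decay along all regular functions. If $m\notin\BZ$ there is only one central cut, and we are done. If $m\in\BZ$ we must also cross the level $0$. There $\CF_0^{\pm1}$ maps $\CS(\oB)$ into $\CS(E_0^\mp)$, so the last assertion of Lemma \ref{lem_inner} applies.
\end{proof}

In the unramified case we define $f^\natural\in\CS_\rho$ as follows. If $m\notin\BZ$, let $\varphi^\natural=1_{\oB(\Fo)}$ at a central stage $\sigma_0$. If $m\in\BZ$, let $\sigma_0=0^+$ and define $\varphi^\natural$ by $\Phi^+=\Phi^-=1_{\Fo^\Lambda\times Y(\Fo)}$. Let $f^\natural$ be the average of $U_{\sigma_0}^{-1}\varphi^\natural$ over $K$.

Our next task is to carry the decay outward from the center. Let $\CA_\sigma$ be the set of $p\in\BQ[X_\sigma]$ with the following two properties.
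\begin{enumerate}
\item[(i)] For every $F$, every element of $U_\sigma\CS_\rho$ decays along $p$.
\item[(ii)] $|p|\le1$ on the support of $U_\sigma f^\natural$, once the residue characteristic is large enough.
\end{enumerate}
This is an integrally closed subalgebra of $\BQ[X_\sigma]$. It is stable under $G(\BQ)$, hence under $G$. At a central stage it is all of $\BQ[X_\sigma]$.

\begin{lem}\label{lem_lower}
Let $\chi,\chi'\in\CC_c\cap X^*(T)$, and suppose that $\chi-\chi'$ is a nonnegative combination of $\Delta$. If $p_\chi\in\CA_\sigma$, then $p_{\chi'}\in\CA_\sigma$.
\end{lem}

\begin{proof}
Let $P=LU\supset B$ be the parabolic subgroup whose Levi factor has simple roots $I_c$. It contains each $S_\alpha$, hence $S$. Let $\Fu$ be the Lie algebra of $S\cap U$. For $x=Sg$ put $\Fu_x=\Ad(g^{-1})\Fu$, and let $\theta_x=\mathrm d\theta\circ\Ad(g)$, a linear form on $\Fu_x$. Consider the irreducible $G$-variety
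\[
\mathfrak M=\{(x,\zeta)\in X\times\Fg^*:\zeta|_{\Fu_x}=\theta_x\}.
\]
Let $V$ be the $G$-span of $p_\chi$. We claim that $p_{\chi'}$ is integral over the ring of functions on $\mathfrak M$ generated by $V$ and $\Fg$.

It suffices to show that $\ord(p_{\chi'})\ge0$ for every discrete valuation $\ord$ of $\BC(\mathfrak M)/\BC$ that is nonnegative on $V$ and $\Fg$. Evaluating $\ord$ on a generic translate of each function gives a $G$-invariant valuation \cite[\S19]{Tim11}. On a regular function, its value is the minimum of $\ord$ on the $G$-span. So we may assume that $\ord$ is invariant. It is then enough to prove that $\ord(\alpha(t))\ge0$ for all $\alpha\in\Delta$. We use the fact that an invariant valuation of the function field of a complete homogeneous variety is trivial.

If $\alpha\in I_c$, the torus $S_\alpha$ has two fixed points $z_1,z_2$ on $P_\alpha/\oB=\BP^1$. They lie in the affine line complementary to the base point. They give two equivariant maps $S_\alpha\backslash P_\alpha\to\BP^1$, namely $g\mapsto g^{-1}z_i$. At $g=t\on$ the difference of these two functions is $\alpha(t)(z_1-z_2)$. Hence $\ord(\alpha(t))\ge0$.

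If $\alpha\notin I_c$, write $x=t\on_L\bar u$, with $\on_L\in\oN\cap L$ and $\bar u$ in the unipotent radical opposite to $U$. We have $e_\alpha\in\Fu$ and $\mathrm d\theta(e_\alpha)=1$, and $\on_L$ fixes $e_\alpha$. Therefore $\alpha(t)=\zeta(\Ad(\bar u^{-1})e_\alpha)$. This is a combination of elements of $\Fg$ with coefficients in $\BC(P\backslash G)$. The claim follows.

Choose a monic equation for $p_{\chi'}$ over $\BQ$, and extend $\theta_x$ to a form $\zeta$ of the same norm. We see that $|p_{\chi'}(x)|$ is bounded by a polynomial in $\|\theta_x\|$ and the absolute values at $x$ of a basis of $V$. In large residue characteristic, it is at most $1$ whenever all these quantities are.

Finally, for $D\in\Fu_x$ we have $R_\sigma(\exp D)\varphi(x)=\psi(\theta_x(D))\varphi(x)$. If $F$ is non-Archimedean and $\varphi$ is smooth, this shows that $\|\theta_x\|$ is bounded on the support of $\varphi$. In the unramified case the bound is $1$ for $K$-invariant $\varphi$, since $\exp D\in K$ for integral nilpotent $D$. If $F$ is Archimedean, differentiation bounds $\|\theta_x\|^j|\varphi(x)|$ by a finite sum of terms $|R_\sigma(D')\varphi(x)|$, with $D'$ independent of $x$. This gives (i) and (ii) for $p_{\chi'}$.
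\end{proof}

For each level let $w=w_\mu=p_\ell$, where $\ell\in X^*(T)$ is a positive multiple of $\ell_\mu$. It is a character of $T$ that is trivial on $A$.

\begin{lem}\label{lem_coord}
We have $w\in\CA_{\mu^\pm}$, and for every $p\in\BQ[E_\mu^\pm]$ we have $w^Jp\in\CA_{\mu^\pm}$ for large $J$. Moreover, $\det\in\CA_\sigma$ at the first stage and $\det^{-1}\in\CA_\sigma$ at the last.
\end{lem}

\begin{proof}
The $\chi\in\CC_c$ with $p_\chi\in\CA_\sigma$ are the lattice points of a convex cone $\CC'_c$, which depends only on the cut. We first show that $\CC'_{\mu\pm\frac12}$ is a neighbourhood of $\ell_\mu$ in $\CC_{\mu\pm\frac12}$. For central cuts $\CC'_c=\CC_c$. We proceed outward, and by symmetry we treat only $\mu<0$.

Assume the assertion for $\ell_\mu$ in $\CC_{\mu+\frac12}$, and put $c=\mu-\frac12$. The roots orthogonal to $\ell_\mu$ are $\pm\Lambda$. So a neighbourhood $\Omega$ of $\ell_\mu$ in $\Lambda^\perp$ lies in both chambers, and we may take it inside $\CC'_{\mu+\frac12}$. For $\chi\in\Lambda^\perp$ the function $p_\chi$ is left $A$-invariant, so multiplication by any function of $p_\chi$ commutes with $\CF_\mu$. Hence $\Omega\subset\CC'_c$. By Lemma \ref{lem_lower}, $\CC'_c$ contains the lattice points of $\CC_c$ in the cone $\mathcal K$ spanned by $\Omega$ and $-\Delta$.

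By (a) and (b), the vectors $(-(\alpha,\lambda))_{\lambda\in\Lambda}$, for $\alpha\in\Delta$, span a cone containing $\mathbb R_{\ge0}^\Lambda$. So $\mathcal K$ contains a neighbourhood of $\ell_\mu$ in $\CC_c$. Furthermore,
\[
\ell_{\mu-1}=(1+|\mu|^{-1})\ell_\mu-|\mu|^{-1}\eta
\]
is an interior point of $\mathcal K$, because $\eta$ has positive coefficients in $\Delta$ and $\ell_\mu$ is not in the span of $\Delta$. This completes the induction. At the last cut, $\det=(\ell_{-m}-\eta)/m$ lies in $\mathcal K\cap\CC_c$, which gives the assertion about $\det^{-1}$.

The lemma is now proved when $p$ is a character of $T$ that is regular on $E^\pm_\mu$. It remains to treat the coordinates of $\on$. For $b\in\oB$ define $\zeta(b)\in\Fg^*$ by $\zeta(b)(D)=(Dw)(b)/w(b)$. This form restricts to $-\ell$ on the Lie algebra of $\oB$. Since $\ell$ is regular for $G$, the group $\oN$ acts simply transitively on the affine space of such forms. Identifying this space with $\oN$, we have $\zeta(t\on)=\zeta(t)\on$. The coordinates of $\zeta(b)$ lie in $\CA_\sigma[w^{-1}]$.

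The left $A$-invariant rational functions on $\oB$ are those pulled back from $H_\alpha\backslash P_\alpha$, for any $\alpha$. They therefore form a $G$-stable field. It contains $w$, so $\zeta(t)$ is a regular function on $T/A$. Hence the coordinates of $\on=\zeta(t)^{-1}\zeta(b)$ lie in $\CA_\sigma[w^{-1}]$.
\end{proof}

Choose generators $p_1,\dots,p_n$ of $\BQ[E_\mu^\pm]$, consisting of the coordinates on $\BG_a^\Lambda$ and a basis of a right $Y$-stable subspace of $\BQ[Y]$. For a fixed large $J$, the map
\[
\iota=(w,w^Jp_1,\dots,w^Jp_n)
\]
has coordinates in $\CA_{\mu^\pm}$. It is injective on $E_\mu^\pm$, and right translations by $Y$ act linearly on its coordinates. For $f\in\CS_\rho$, let $\Phi^\pm_\mu$ be attached to $\varphi^\pm=U_{\mu^\pm}f$ by \eqref{eq_Phi}.

\begin{prp}\label{prp_est}
The functions $\Phi^\pm_\mu$ extend to smooth functions on $F^\Lambda\times Y$, of Schwartz type in the first variable, and \eqref{eq_FT} holds everywhere. There is $\kappa>0$, depending only on $G$, such that for all $j$,
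\begin{equation}\label{eq_est}
|\Phi^\pm_\mu|\ll_j|w|^{-\kappa}(1+\|\iota\|)^{-j}.
\end{equation}
If $F$ is non-Archimedean, $\|\iota\|$ is bounded on the support. These bounds are uniform for the translates $R(g)f$ with $g$ in a compact set.
\end{prp}

\begin{proof}
Let $F$ be non-Archimedean. The assertion on supports is Lemma \ref{lem_coord}. Both functions are right invariant under a compact open subgroup of $Y$, so $\|\Phi^\pm_\mu(\cdot,y)\|_2\ll\|f\|_2$. They are supported where $|x_\lambda|,|\xi_\lambda|\ll|w(y)|^{-J}$. So both are Schwartz functions, and by Cauchy--Schwarz
\begin{equation}\label{eq_padic}
|\Phi_\mu^\pm(\cdot,y)|\le\|\Phi_\mu^\mp(\cdot,y)\|_1\ll|w(y)|^{-J|\Lambda|/2}\|f\|_2 .
\end{equation}

Let $F$ be Archimedean. Apply the Sobolev inequality in $y$ on left translates of a fixed compact subset of $Y$. For all $j$, and uniformly in $y$, it gives
\[
\big\|(1+\|\iota(\cdot,y)\|)^j\,\Phi^\pm_\mu(\cdot,y)\big\|_{L^2(F^\Lambda)}\ll_j1.
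\]
The same holds for the derivatives in $y$. The bound for $\Phi_\mu^\mp$ shows that each Sobolev norm of $\Phi_\mu^\pm(\cdot,y)$ is dominated by a power of $1+|w(y)|^{-1}$. In particular these are Schwartz functions.

For a fixed large $d$, the value of a function at $x$ is dominated by the geometric mean of its $H^d$-norm and its $L^2$-norm on the unit ball around $x$. On that ball, $\iota$ varies by at most a power of $1+|w|$. So the second norm is $O_j((1+\|\iota(x,y)\|)^{-j})$, and \eqref{eq_est} follows.

The uniformity holds because each coordinate of $\iota$ lies in a finite-dimensional $G$-submodule of $\CA_\sigma$. Since $w$ is a coordinate of $\iota$, we may enlarge $\kappa$ and use the same value for all $F$.
\end{proof}

\begin{prp}\label{prp_basic}
In the unramified case, a multiple $f^\circ$ of $f^\natural$ has the following properties. Its norm is bounded independently of $F$. Each $\Phi_\mu^\pm$ is supported where $\|\iota\|\le1$ and satisfies $|\Phi^\pm_\mu|\le|w|^{-\kappa}$. On the locus $|w|=1$, it is the characteristic function of $\Fo^\Lambda\times Y(\Fo)$.
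\end{prp}

\begin{proof}
Work at the stage $\sigma_0$, and give $\oB(\Fo)$ volume $1$. The set $S(\Fo)\oB(\Fo)$ has proportion $1-O(q^{-1})$ in $K$, and $\psi\circ\theta$ is trivial on $S(\Fo)$. So, on average over $g\in K$, the unit vector $R_{\sigma_0}(g)1_{\oB(\Fo)}$ equals $1$ on a subset of $\oB(\Fo)$ of volume $1-O(q^{-1})$. Also $\|\varphi^\natural-1_{\oB(\Fo)}\|=O(q^{-\frac12})$. It follows that
\[
\|U_{\sigma_0}f^\natural-1_{\oB(\Fo)}\|=O(q^{-\frac12}).
\]
Thus the constant value of $U_{\sigma_0}f^\natural$ on $\oB(\Fo)$ is $1+O(q^{-\frac12})$. Divide by it to get $f^\circ$.

The assertion on supports is Lemma \ref{lem_coord}. If $|w|=1$ and $\|\iota\|\le1$, the point lies in $\Fo^\Lambda\times Y(\Fo)$. A function supported in $\Fo^\Lambda$ whose Fourier transform is supported in $\Fo^\Lambda$ is a multiple of $1_{\Fo^\Lambda}$, and is its own transform. Since $u_c\in\oN(\Fo)$, the value on $\oB(\Fo)$ is therefore $1$ at every stage. Where $|w|\le q^{-1}$, the constant in \eqref{eq_padic} is absorbed by enlarging $\kappa$.
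\end{proof}

We call $f^\circ$ the \emph{basic vector}. It is identified with the $L$-function in Corollary \ref{cor_L}.

\subsection{Hankel Transforms and Irregular Distributions}

The Kuznetsov orbital integral of a function $\varphi$ on $\oB$ is
\[
\CO(\varphi)(t)=\int_{\oN}\varphi(t\on)\psi^{-1}(\on)\ud\on .
\]
For a Whittaker function, this is the usual orbital integral in the half-density normalization of \cite{Sak19,Li24}, after translation by the longest Weyl element. Put $\CD_\rho=\CO(\CS_\rho)$ and $\CD_{\rho^\vee}=\CO(\CF_\rho\CS_\rho)$.

\begin{thm}\label{thm_hankel}
For $f\in\CS_\rho$ we have $\CO(\CF_\rho f)=\CH_\rho(\CO(f))$, with $\CH_\rho$ given by \eqref{eq_main}. Each $\CF_\mu$ in that formula is the Fourier transform of a Schwartz function, in the coordinates \eqref{eq_Phi}.
\end{thm}

\begin{proof}
For $x\in F^\Lambda$ and $t'\in T'$ put
\[
\CO_\mu^\pm(x,t')=\int_{\oN}\Phi_\mu^\pm(x,t'\on)\psi^{-1}(\on)\ud\on.
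\]
By Proposition \ref{prp_est} these integrals converge, and they are continuous and rapidly decreasing in $x$. By Fubini's theorem, $\CO_\mu^-(\cdot,t')$ is the Fourier transform of $\CO^+_\mu(\cdot,t')$. So both are Schwartz functions, and $\CO$ commutes with $\CF_\mu$. Next, $u_ct\on=t(t^{-1}u_ct)\on$, and $\psi(t^{-1}u_ct)=\psi(-\sum_{\alpha\in I_c}\alpha(t))$. Hence $\CO\circ M_c=\psi_c\circ\CO$.
\end{proof}

\begin{dfn}
The \emph{irregular distributions} are the values $\CO_\mu^\pm(x,t')$ at the points where some coordinate of $x$ vanishes.
\end{dfn}

They are limits of the normalized partial products of \eqref{eq_main}. In particular they depend only on $\CO(f)$. Each step is invertible, so they are equally determined by $\CH_\rho(\CO(f))$.

\section{Global Theory}\label{sec_global}

\subsection{The Poisson Summation Formula}

Let $k$ be a number field, $\BA$ its ring of adeles and $\psi$ a nontrivial character of $k\backslash\BA$. Let $\CS_\rho(\BA)$, $\CD_\rho(\BA)$ and $\CD_{\rho^\vee}(\BA)$ be the restricted tensor products with respect to $f_v^\circ$, $\CO(f_v^\circ)$ and $\CO(\CF_\rho f^\circ_v)$. By Proposition \ref{prp_basic}, the products of the local functions $\Phi_\mu^\pm$ and $\CO_\mu^\pm$ are well defined on adelic points. The local Hankel transforms give a map $\CH_{\rho,\BA}$. Define the boundary sums
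\[
\partial_\mu^\pm=\sum_{t'\in T'(k)}\ \sum_{\substack{x\in k^{\Lambda_\mu}\\ \prod x_\lambda=0}}\CO_\mu^\pm(x,t'),
\]
where $T'$ is the torus chosen for the level $\mu$.

\begin{dfn}
For $\phi\in\CD_\rho(\BA)$ and $\phi'\in\CD_{\rho^\vee}(\BA)$, put
\[
\KTF_\rho(\phi)=\sum_{t\in T(k)}\phi(t)+\sum_\mu\partial_\mu^+(\phi),\qquad
\KTF_{\rho^\vee}(\phi')=\sum_{t\in T(k)}\phi'(t)+\sum_\mu\partial^-_\mu(\phi').
\]
\end{dfn}

\begin{thm}\label{thm_psf}
These sums converge absolutely, and for every $\phi\in\CD_\rho(\BA)$ we have
\[
\KTF_\rho(\phi)=\KTF_{\rho^\vee}(\CH_{\rho,\BA}(\phi)).
\]
\end{thm}

\subsection{A Direct Proof}

\begin{lem}\label{lem_conv}
For $f\in\CS_\rho(\BA)$, the sum of $|\Phi_\mu^\pm(x,y\on)|$ over $(x,y)\in E_\mu^\pm(k)$ is bounded uniformly for $\on$ in a compact subset of $\oN(\BA)$.
\end{lem}

\begin{proof}
The bounds of Propositions \ref{prp_est} and \ref{prp_basic} are stable under these translations. Multiply them over all places. The factors $|w|_v^{-\kappa}$ cancel by the product formula. The conditions at the finite places confine $\iota(x,y)$ to a lattice in $(k\otimes\mathbb R)^{n+1}$, and the Archimedean factors decrease rapidly on this lattice. Since $\iota$ is injective, the sum converges.
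\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_psf}]
Write $\phi=\CO(f)$ and $\phi_\sigma=\CO(U_\sigma f)$. Integrating Lemma \ref{lem_conv} over $\oN(k)\backslash\oN(\BA)$, we see that the sum of $\CO_\mu^\pm$ over $k^\Lambda\times T'(k)$ converges absolutely.

Fix $t'\in T'(k)$. The local factors of $\CO^+_\mu(\cdot,t')$ are Schwartz functions, and almost all of them are $1_{\Fo_v^\Lambda}$. Its Fourier transform is $\CO_\mu^-(\cdot,t')$. Apply the classical Poisson summation formula on $k^\Lambda$, and sum over $t'$. Since $|x|=1$ for $x\in(k^\times)^\Lambda$, we get
\[
\sum_{t\in T(k)}\phi_{\mu^+}(t)+\partial_\mu^+=\sum_{t\in T(k)}\phi_{\mu^-}(t)+\partial_\mu^-.
\]
The factors $\psi_c$ equal $1$ on $T(k)$, so $\phi_{\mu^-}$ and $\phi_{(\mu-1)^+}$ have the same sum. Adding the identities over all $\mu$ proves the theorem.
\end{proof}

\section{Analytic Continuation and Functional Equations}\label{sec_feq}

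\subsection{Principal Series}

Return to a local field. For a $\psi^{-1}$-Whittaker function $W$ of moderate growth, put
\[
\CZ(s,f,W)=\int_{N\backslash G}f(g)W(g)|\det g|^s\ud g.
\]
In the unramified case we give $N\backslash NK$ volume $1$. For $f\in\CS_\rho$, $t\in T$ and $g\in K$, we have
\begin{equation}\label{eq_gauge}
|f(tg)|\ll_j\delta^{\frac12}(t)\Big(1+|\det t|+|w_m(t)|+\sum_{\alpha\in\Delta}|\alpha(t)|\Big)^{-j}.
\end{equation}
If $F$ is non-Archimedean, the quantity in parentheses is bounded on the support. This follows from Lemma \ref{lem_coord}, the Sobolev inequality on $\oB$, and the identity $f(tx_\alpha(z)g)=\psi(\alpha(t)z)f(tg)$.

Now $|w_m|$ is a positive power of $|\det|^m|\eta|^{-1}$. So each $|\alpha(t)|^{-1}$ is bounded by a power of $|\det t|^{-1}$ times a power of the quantity in parentheses. Hence $\CZ(s,f,W)$ converges for $\Re(s)\gg0$. In the same way, $\CZ(s,\CF_\rho f,W)$ converges for $\Re(s)\ll0$. If $F$ is non-Archimedean, both $f$ and $\CF_\rho f$ have compact support modulo $N$ on each fiber of $|\det|$.

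For a character $\nu$ of $T$ and $h\in\Ind_{\oB}^G\nu$, the Jacquet integral $W_h(g)=\int_Nh(ng)\psi(n)\ud n$ converges when $\Re(\nu)$ is strictly antidominant. For fixed $h|_K$ it is entire in $\nu$, with locally uniform moderate growth, and it is polynomial in $\nu$ if $F$ is non-Archimedean. For every $\nu$ it spans the space of Whittaker functionals; see \cite{CS80} and \cite[\S15.4]{Wal92}. Write $L(s,\nu,\rho)=\prod_{\lambda\in\Psi}L(s,\nu\circ\lambda)$, and define $\epsilon$, $\gamma$ and the factors for $\rho^\vee$ in the same way.

\begin{prp}\label{prp_ps}
Let $f\in\CS_\rho$. If $F$ is Archimedean, assume that $f\in\CS(N,\psi\backslash G)$. For every $\nu$ and $h$, both zeta integrals continue meromorphically, and
\[
\CZ(s,\CF_\rho f,W_h)=\gamma(\tfrac12+s,\nu,\rho,\psi)\,\CZ(s,f,W_h).
\]
\end{prp}

\begin{proof}
First let $\Re(\nu)$ be close to $-r\eta$, with $r$ large. For each stage put
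\[
\CZ_\sigma(s)=\int_Kh(g)\int_{\oB}(U_\sigma R(g)f)(t\on)\,\nu(t)|\det t|^s\ud t\ud\on\ud g.
\]
This depends only on the cut $c$ of $\sigma$, and we also write $\CZ_c$. At the two ends, the Iwasawa decomposition identifies it with $\CZ(s,f,W_h)$ and $\CZ(s,\CF_\rho f,W_h)$, for a suitable measure on $K$.

Suppose that $|\Re(s)-r\mu|<\frac14$. Then the real part of $\nu|\det|^s$ is $-r\ell_\mu$ plus a bounded term, and it pairs with each $\lambda\in\Lambda_\mu$ to less than $\frac12$ in absolute value. The term $-r\ell_\mu$ contributes a large power of $|w_\mu|$. Since $|p_i|\le|w_\mu|^{-J}\|\iota\|$, the estimate \eqref{eq_est} shows that both $\CZ_{\mu^\pm}(s)$ converge absolutely. Tate's local functional equation, applied to \eqref{eq_FT}, gives on this strip
\[
\CZ_{\mu^-}(s)=\prod_{\lambda\in\Lambda_\mu}\gamma(\tfrac12+s,\nu\circ\lambda,\psi)\cdot\CZ_{\mu^+}(s).
\]
By convexity, $\CZ_c$ converges between the strips of its two levels, and the two zeta integrals converge on the remaining half-planes. Therefore the holomorphic functions
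\[
\CZ_c(s)\prod_{(\eta,\lambda)<c}L(\tfrac12+s,\nu\circ\lambda)^{-1}\prod_{(\eta,\lambda)>c}\Big(\epsilon(\tfrac12+s,\nu\circ\lambda,\psi)L(\tfrac12-s,\nu^{-1}\circ\lambda)\Big)^{-1}
\]
glue to an entire function. That is,
\begin{equation}\label{eq_entire}
\frac{\CZ(s,f,W_h)}{L(\frac12+s,\nu,\rho)}=\frac{\CZ(s,\CF_\rho f,W_h)}{\epsilon(\frac12+s,\nu,\rho,\psi)L(\frac12-s,\nu,\rho^\vee)}
\end{equation}
is entire, for $\nu$ in an open set.

If $F$ is non-Archimedean, the two sides are Laurent series in $q^{-s}$ and in $q^s$, whose coefficients are polynomials in $\nu$. The coefficients agree on an open set, hence for all $\nu$. So the two sides are always the same Laurent polynomial. If $F$ is Archimedean, then $\CZ(s,f,W_h)$ is entire in $(s,\nu)$. For $\nu$ in any given ball, $\CZ(s,\CF_\rho f,W_h)$ is holomorphic in $(s,\nu)$ when $\Re(s)\ll0$. The identity theorem finishes the proof.
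\end{proof}

\begin{cor}\label{cor_L}
In the unramified case, let $W^\circ$ be the spherical Whittaker function with parameter $\nu$ and $W^\circ(1)=1$. Then
\[
\CZ(s,f^\circ,W^\circ)=L(\tfrac12+s,\nu,\rho),\qquad\CZ(s,\CF_\rho f^\circ,W^\circ)=L(\tfrac12-s,\nu,\rho^\vee).
\]
\end{cor}

\begin{proof}
As $W^\circ$ is polynomial in $\nu$, we may assume that $\nu$ is in general position, so that $W^\circ=W_h$ for some $h$. By Lemma \ref{lem_coord}, $f^\circ$ is supported where $|\det|\le1$, and $\CF_\rho f^\circ$ where $|\det|\ge1$. So \eqref{eq_entire} is a power series in both $q^{-s}$ and $q^s$, and it is constant. If $|\det t|=1$ and $f^\circ(t)\neq0$, then $|\eta(t)|\ge1$ and $|\alpha(t)|\le1$ for all $\alpha\in\Delta$. This forces $t\in T(\Fo)$. Hence the constant is $f^\circ(1)=1$.
\end{proof}

Together with Theorem \ref{thm_equiv}, this is the fundamental lemma for the whole spherical Hecke algebra.

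\subsection{Global Zeta Integrals}

For $f\in\CS_\rho(\BA)$, consider the Poincar\'e series $P_f(g)=\sum_{\gamma\in N(k)\backslash G(k)}f(\gamma g)$. On $|\det|=q^{-j}$, the basic vector is supported where $|\alpha(t)|\le1$ and $|\eta(t)|\ge q^{-mj}$. This set has volume $q^{O(j)}$. The norm of $f^\circ$ is bounded, so Cauchy--Schwarz and \eqref{eq_gauge} show that $|f||\det|^r$ is integrable on $N(\BA)\backslash G(\BA)$ for $r\gg0$. The same holds for the derivatives of $f$. By the Sobolev inequality, $P_f$ converges locally uniformly. Moreover, $|P_f||\det|^r$ is integrable on $G(k)\backslash G(\BA)$ for $r\gg0$. The same is true of $P_{\CF_\rho f}$ for $r\ll0$.

Call $f=\otimes f_v$ \emph{regular} if for each stage $\sigma$ there is a finite place $v_\sigma$ with $U_\sigma f_{v_\sigma}\in\CS(\oB)$.

\begin{prp}\label{prp_global}
Let $f$ be regular. Then $P_f=P_{\CF_\rho f}$. Let $\Pi$ be a unitary cuspidal representation with a nonzero Whittaker function $W=\otimes W_v$, and let $\mathsf S$ be a finite set of places outside of which $f_v=f_v^\circ$ and $W_v=W_v^\circ$. Then
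\[
L^{\mathsf S}(\tfrac12+s,\Pi,\rho)\prod_{v\in\mathsf S}\CZ(s,f_v,W_v)
\]
extends to an entire function. For $\Re(s)\ll0$ it equals
\[
L^{\mathsf S}(\tfrac12-s,\Pi,\rho^\vee)\prod_{v\in\mathsf S}\CZ(s,\CF_\rho f_v,W_v).
\]
\end{prp}

\begin{proof}
Repeat the proof of Theorem \ref{thm_psf} with $\Phi_\mu^\pm$ in place of $\CO^\pm_\mu$, using $u_c\in\oN(k)$. All boundary terms vanish, so $f$ and $\CF_\rho f$ have the same sum over $\oB(k)$. Each of them is supported in $N\oB$ at some place. Hence $P_f(1)=P_{\CF_\rho f}(1)$. The same applies to $R(g)f$ whenever $g_{v_\sigma}=1$ for all $\sigma$. By weak approximation and continuity, $P_f=P_{\CF_\rho f}$.

It follows that $|P_f||\det|^r$ is integrable for every real $r$. Its pairing with a cusp form in $\Pi\otimes|\det|^s$ is therefore entire. Unfold in the two ways and use Corollary \ref{cor_L}.
\end{proof}

The factors at the places $v_\sigma$ can be chosen nonzero. Indeed, take distinct places at which $\Pi$ is unramified. By Propositions \ref{prp_contains} and \ref{prp_ps}, the zeta integrals do not all vanish on $U_\sigma^{-1}\CS(X_\sigma)$. This space is spanned by the translates of $U_\sigma^{-1}\CS(\oB)$, and a translation can be moved onto $W_v$. At the other places of $\mathsf S$ we can take $f_v\in\CS(N,\psi\backslash G)$, for which the zeta integral is entire. In this way the summation formula yields the meromorphic continuation of $L^{\mathsf S}(s,\Pi,\rho)$ and a functional equation.

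\section{Isolation of the Spectrum}\label{sec_iso}

Let $\gamma(s,\pi,\rho,\psi)$ be Shahidi's factor. We use the following standard properties; see \cite[\S3]{Sha90}.
\begin{enumerate}
\item It is multiplicative. For a generic subquotient of $\Ind\,\nu$ it equals $\gamma(s,\nu,\rho,\psi)$. If $F$ is non-Archimedean, $\tau$ is a generic supercuspidal representation of a Levi subgroup and $\nu$ is an unramified character, then on the generic subquotient of $\Ind(\tau\otimes\nu)$ it equals $Q_1(\nu,q^{-s})/Q_2(\nu,q^{-s})$. Here the $Q_i$ are Laurent polynomials, and $Q_2(\nu,\cdot)\neq0$ for every $\nu$.
\item Put $\psi_a(x)=\psi(ax)$, and let $z_a=\prod_{\lambda\in\Psi}\lambda(a)$, which is central. Then
\[
\gamma(\tfrac12+s,\pi,\rho,\psi_a)=\omega_\pi(z_a)|\det z_a|^s\gamma(\tfrac12+s,\pi,\rho,\psi).
\]
\item For a globally generic cuspidal representation $\Pi$,
\[
L^{\mathsf S}(s,\Pi,\rho)=\prod_{v\in\mathsf S}\gamma(s,\Pi_v,\rho,\psi_v)\cdot L^{\mathsf S}(1-s,\Pi,\rho^\vee).
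\]
\end{enumerate}

\begin{thm}\label{thm_gamma}
Let $F$ be a local field of characteristic zero, and let $\pi$ be an irreducible $\psi^{-1}$-generic representation of $G(F)$. For every $f\in\CS(N,\psi\backslash G)$, every Whittaker function $W$ of $\pi$ and $\Re(s)\ll0$,
\[
\CZ(s,\CF_\rho f,W)=\gamma(\tfrac12+s,\pi,\rho,\psi)\,\CZ(s,f,W).
\]
\end{thm}

\begin{proof}
Call $\pi$ \emph{good} if the theorem holds for it. By Proposition \ref{prp_ps}, generic quotients of principal series are good. These include all generic Archimedean and all generic unramified representations. From now on $F$ is non-Archimedean.

\emph{Step 1: changing $\psi$.} Let $a$ be a square, and choose $t_a\in T(F)$ with $\alpha(t_a)=a$ for all $\alpha\in\Delta$. Replacing $\psi$ by $\psi_a$ composes $\BF_\lambda$ with translation by $\lambda(a)^{-1}$. The sum of the weights above a cut $c$ pairs to $1$ with each $\alpha\in I_c$. So moving these translations past $u_c$ turns $y_\alpha(-1)$ into $y_\alpha(-a)$. It follows that the $\psi_a$-transform of $f(t_a\,\cdot)$ is $(\CF_\rho f)(z_a^{-1}t_a\,\cdot)$. By (2), goodness is unchanged. We may therefore assume that $F=k_{v_0}$ for a number field $k$, and that $\psi$ is the local component of a global character.

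\emph{Step 2: isolating one place.} Let $\Pi$ be a globally generic cuspidal representation such that $\Pi_v$ is good for all $v\neq v_0$. We claim that $\Pi_{v_0}$ is good. Complete the given data at $v_0$ to a regular $f$ and a global $W$, as described after Proposition \ref{prp_global}, so that the other local zeta integrals are nonzero. Compare that proposition with (3). The factors at $v\ne v_0$ cancel, by goodness and, at the places $v_\sigma$, by Proposition \ref{prp_ps}. What remains is the claim.

\emph{Step 3: globalizing.} We use Poincar\'e series, as in \cite[\S5]{Sha90}. Choose nonzero $f_v\in\CS(N,\psi_v\backslash G)$ at all finite places, almost all of them $K_v$-invariant with support $NK_v$ and $f_v(1)=1$. Assume that one of them lies in a supercuspidal Bernstein component. Since $N\backslash G$ is quasi-affine, we can choose $f_\infty$ with such small compact support that, at some $g$, the series $P_f(g)$ has exactly one nonzero term. Then $P_f$ is nonzero and compactly supported. It is cuspidal, because its constant terms factor through Jacquet modules. So it pairs nontrivially with some unitary cuspidal representation $\Pi$. Unfolding shows that $\Pi$ is globally generic, and that $f_v$ pairs nontrivially with the Whittaker model of $\Pi_v$ for every $v$.

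Let $\pi$ be supercuspidal. Take $f_{v_0}$ in the component of $\pi^\vee$, and $f_v$ invariant under $K_v$ at all other finite places. Then $\Pi_{v_0}$ is a twist of $\pi$ by a power of $|\det|$, and the other finite components are unramified. By Step 2, $\pi$ is good. This holds over every $p$-adic field.

\emph{Step 4: the general case.} Write $\pi$ as a quotient of $\Ind(\tau\otimes\nu_0)$, with $\tau$ a generic supercuspidal representation of a Levi subgroup. The Whittaker functions of $\pi$ are Jacquet integrals $W_{h,\nu_0}$, and $W_{h,\nu}$ is polynomial in the unramified character $\nu$ \cite{CS80}. Consider the set of $\nu$ such that
\[
Q_2(\nu,q^{-s})\,\CZ(s,\CF_\rho f,W_{h,\nu})=Q_1(\nu,q^{-s})\,\CZ(s,f,W_{h,\nu})
\]
as Laurent series in $q^s$, for all $f$ and $h$. This set is Zariski closed. It suffices to show that it is everything.

Suppose not. Then there is a nonzero element $z$ of the Bernstein center, supported on this component, which vanishes on that set and at all reducible $\Ind(\tau\otimes\nu)$. Choose a nonzero $f_{v_0}$ in the image of the transpose of $z$ on $\CS(N,\psi\backslash G)$. It pairs trivially with every irreducible representation killed by $z$. At a second place, with large residue field, generic supercuspidal representations exist \cite[\S6]{DR09}, and we take $f_v$ in a supercuspidal component. At the other finite places take $f_v$ invariant under $K_v$.

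Step 3 produces $\Pi$ with $z(\Pi_{v_0})\ne0$ and with all its other components good. So $\Pi_{v_0}$ is an irreducible $\Ind(\tau\otimes\nu)$, and it is good by Step 2. Hence $z(\Pi_{v_0})=0$, a contradiction.
\end{proof}

Theorems \ref{thm_equiv} and \ref{thm_gamma} say that $\CF_\rho$ is the Fourier transform attached to $\rho$ on the Whittaker space. By Theorem \ref{thm_hankel}, the Hankel transform of $\rho$ is therefore given by \eqref{eq_main}.

\end{document}
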